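# THRESHOLD GROWTH IN POLLUTED ENVIRONMENTS

Claude

*Autonomous unpublished manuscript*

We study bootstrap percolation on $\mathbf Z^d$ with threshold $r$, when each site is initially occupied with probability $p$ and permanently closed with probability $q$. For all $d>r$, we show that a small density of closed sites, chosen independently of $p$, leaves only finite holes in the occupied set. This proves a conjecture of Morris. For $r=d\ge2$, we show that as $p\to0$ the final density has a sharp transition from 1 to 0 at $q=\lambda_dp^d$, for a constant $\lambda_d\in(0,\infty)$. To our knowledge, the exponent is new for $d\ge3$, and the existence of the constant is new in every dimension.

**1. Introduction.** A local growth rule that fills a perfect lattice may or may not tolerate a small density of errors. For supercritical rules with random delays, Gravner and Griffeath [10] found the deciding feature: whether the dynamics repairs a finite hole dug into an advancing front. When it does, the errors are dominated by a Toom rule [17], remain in small islands, and leave the limit shape exactly as it was. When it does not, they accumulate. In this paper we apply this principle to bootstrap percolation with permanent obstacles. Here a front cannot move without help from initially occupied sites, and these may be far rarer than the obstacles.

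Without obstacles, bootstrap percolation with threshold $r\le d$ fills $\mathbf Z^d$ from any positive initial density $p$ [16, 18]. Gravner and McDonald [14] added closed sites of density $q$ and showed that, for $d=r=2$, the final density tends to 1 if $q\le cp^2$ and to 0 if $q\ge Cp^2$. Morris [15] conjectured that the picture is different whenever $d>r$: for small fixed $q$, the occupied set should percolate for *every* $p>0$. The case $r=1$ is site percolation, and Gravner and Holroyd [11] proved the case $r=2$. As far as we know, the conjecture has remained open for every $r\ge3$. For $d=r=3$, Gravner, Holroyd and Sivakoff [13] placed the transition between $p^3/\log^3(1/p)$ and $Cp^2$. They improved the upper bound to $Cp^3$ for a modified rule, and left the exponent for the standard rule open. We settle both problems in all dimensions.

The model is as follows. Let $d\ge2$. Each site of $\mathbf Z^d$ is independently a *seed* with probability $p>0$, *closed* with probability $q$, and empty otherwise. Seeds are occupied from the start, occupied sites stay occupied, and closed sites are never occupied. Under the *standard rule* with threshold $r$, an empty site becomes occupied once at least $r$ of its $2d$ nearest neighbors are. Under the *modified rule*, it needs occupied neighbors in at least $r$ different coordinate directions.

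THEOREM 1. *There are constants $q_0>0$ and $C$, depending only on $d$, such that the following holds for either rule whenever $r<d$, $q\le q_0$ and $p>0$. Almost surely, the eventually occupied set has an infinite connected component, and all connected components of its complement are finite. The origin is eventually occupied with probability at least $1-Cq$.*

THEOREM 2. *Consider the standard rule with $r=d$. There is a $\lambda_d\in(0,\infty)$ such that, as $p\to0$ with $q=q(p)$,*

$$P(\text{the origin is eventually occupied})\to\begin{cases}1,&\text{if }\limsup q/p^d<\lambda_d,\\ 0,&\text{if }\liminf q/p^d>\lambda_d.\end{cases}$$

The two cases differ in their ability to repair holes. Consider a front moving in direction $\mathbf 1=(1,\dots,1)$. When $r<d$, it leaves an empty site behind only if it has also left behind two of the $d$ preceding neighbors. This is a Toom rule, so the holes caused by closed sites stay small, whatever the value of $p$. We will see that they also stay small behind flat faces, which must wait for seeds.

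When $r=d$, one closed site holds back an entire orthant, until seeds break its $d$ edges at distance of order $1/p$. Such orthants can support one another when $q/p^d$ is large enough. We define $\lambda_d$ through a continuum model of these walls. Below $\lambda_d$, the ability to repair holes returns on the level of large blocks, and Theorem 1 applies.

Section 2 contains a covering lemma that is used for both theorems, and Section 3 proves Theorem 1. Section 4 introduces the continuum model and shows that its transition is sharp. The two halves of Theorem 2 occupy Sections 5 and 6, and Section 7 discusses the modified rule and what remains open.

Throughout, $B(x,s)$ is the closed Euclidean ball, inequalities between vectors hold in every coordinate, and "w.h.p." means with probability tending to 1.

**2. Enclosing sparse defects.** Fix $a,\varepsilon\in(0,1)$ and a finite set $\mathcal U$ of unit vectors such that

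$$\max_{u\in\mathcal U}u\cdot x\ge a|x|\qquad\text{for all }x\in\mathbf R^d.\tag{2.1}$$

A *cell* is a bounded set $Z=\bigcap_{u\in\mathcal U}P_u\subset\mathbf R^d$, where the sets $P_u$ satisfy

$$x\notin P_u\ \text{ and }\ u\cdot v\ge\varepsilon|v|\quad\Longrightarrow\quad x+v\notin P_u.\tag{2.2}$$

The next lemma is our substitute for Toom's theorem. The decomposition into islands comes from [8, 9], and closely related covers are used for subcritical bootstrap percolation in [3, 4].

LEMMA 2.1. *Given $K\ge1$, there is an $\eta_0=\eta_0(d,a,\varepsilon,K)>0$ with the following property. Let $D\subset\mathbf Z^d$ be a random set with $P(x\in D)\le\eta\le\eta_0$ for all $x$, whose restrictions to sets more than $K$ apart are independent. Then a.s. there is a family of cells such that:*

(1) *for each $x\in D$, the ball $B(x,K)$ lies in a cell;*

(2) *distinct cells are more than $K$ apart;*

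(3) *for all $m,s\ge0$, a given point is within distance $K$ of a cell of diameter at least $s$ with probability at most $C_m\eta(1+s)^{-m}$, where $C_m=C_m(d,a,\varepsilon,K)$.*

PROOF. For a large constant $A$, put $\alpha_0=A$, $\beta_k=A^{k+1}\alpha_k$, $\alpha_{k+1}=20\beta_k$ and $\rho_k=3\alpha_k/a$. Let $D_0=D$. An *island of rank $k$* is a nonempty $J\subset D_k$ of diameter at most $\alpha_k$ and at distance more than $\beta_k$ from $D_k\setminus J$. Remove all such islands from $D_k$ to get $D_{k+1}$.

If $x\in D_{k+1}$, then $D_k$ contains $x$ and a site $y$ with $\alpha_k/2<|x-y|\le2\beta_k$. The event $x\in D_k$ depends only on $D\cap B(x,\alpha_k/5)$. Hence $\pi_k=\sup_xP(x\in D_k)$ satisfies $\pi_{k+1}\le(5\beta_k)^d\pi_k^2$. As $\log\beta_k=O(k^2)$, this gives

$$\pi_k\le(C\eta)^{2^k}.\tag{2.3}$$

Take $\eta_0=1/(2C)$. Then a.s. every site of $D$ belongs to an island. Choose a site $y_J$ in each island $J$.

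Fix an island $J_0$ of rank $n$ and $u\in\mathcal U$. Let $\Gamma_k$ be the convex cone $\{v:u\cdot v\le-2^{-k}\varepsilon|v|\}$. Start with $P=\{x:u\cdot(x-y_{J_0})\le2\alpha_n\}$. At stages $k=n-1,\dots,0$, add to $P$ the set $B(y_J,2\rho_k)+\Gamma_k$ for each island $J$ of rank $k$ such that $B(y_J,2\rho_k)$ meets $P$. After stage $k$ we have $P+\Gamma_k\subset P$, so the final set $P_u$ satisfies (2.2).

These additions are local. If $z\in P$, $|b-z|\le4\rho_k$ and $v\in\Gamma_k$, then

$$u\cdot(b+v-z)+2^{-k-1}\varepsilon|b+v-z|\le8\rho_k-2^{-k-1}\varepsilon|v|.$$

Thus $b+v\in z+\Gamma_{k+1}\subset P$ once $|v|\ge2^{k+4}\rho_k/\varepsilon$. For large $A$, the points added for $J$ therefore lie in $B(y_J,\beta_k/4)$. Consequently, after stage $k$, each ball $B(y_J,2\rho_k)$ of rank $k$ is contained in $P$ or disjoint from it. The later stages add only points within distance $\sum_{j<k}\beta_j/2\le\alpha_k$ of $P$.

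Let $Z(J_0)=\bigcap_uP_u$. By (2.1),

$$B(y_{J_0},2\alpha_n)\subset Z(J_0)\subset B(y_{J_0},\rho_n).$$

It follows that cells of equal rank are more than $K$ apart. A cell of rank $k<n$ is either contained in $Z(J_0)$ or at distance at least $\rho_k-\alpha_k>K$ from it. Summing (2.3) over the possible positions of an island and over ranks with $2\rho_k\ge s$ gives (3). It also shows that each point lies in finitely many cells. The maximal cells then satisfy (1)–(3). $\square$

**3. Proof of Theorem 1.** By monotonicity, it is enough to treat the modified rule with $r=d-1$. Call a set $V\subset\mathbf Z^d$ *stable at $x$* if one of the following holds: $x\notin V$; $x$ is closed; or $x$ is not a seed and there are two directions $i$ for which both $x+e_i$ and $x-e_i$ are in $V$. The set of sites that are never occupied is stable everywhere.

For $\sigma\in\{\pm1\}^d$, the *$\sigma$-predecessors* of $x$ are the $d$ sites $x-\sigma_ie_i$. Let $F_\sigma$ be the smallest set that contains the closed sites and every site with at least two $\sigma$-predecessors in it. This is our Toom rule. Note that it does not involve the seeds.

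LEMMA 3.1. *There is a $q_0>0$ such that, for $q\le q_0$, a given site lies in a component of $F_\sigma$ of diameter at least $s\ge0$ with probability at most $C_mq(1+s)^{-m}$, for every $m$. This holds even if diagonal neighbors are regarded as adjacent.*

PROOF. Take $\sigma=\mathbf 1$. Let $u_0$ be the unit vector in direction $-\mathbf 1$, and let $u_i$, $1\le i\le d$, be the one in direction $e_i-\mathbf 1/(2d)$. These vectors span $\mathbf R^d$ and have a vanishing combination with positive coefficients, so (2.1) holds for some $a$. For small $\varepsilon$, we have $u_i\cdot(-e_j)\ge\varepsilon$ whenever $j\ne i$.

Apply Lemma 2.1 to the closed sites, with $K=2d$. By (2.2), a site outside a cell has at most one predecessor in it. Since the cells are separated, their union contains $F_\sigma$, and each component of $F_\sigma$ lies in one cell. $\square$

Assume $q\le q_0$ from now on. As in [16], we use induction on the dimension of the face that is being filled.

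A *flat* of dimension $n$ is a set $E=z+\mathbf Z^I$, where $I\subset\{1,\dots,d\}$ and $|I|=n$, together with signs $\tau_j$ for $j\notin I$. Let $F_E$ be the intersection of the $F_\sigma$ over all $\sigma$ that agree with $\tau$ outside $I$. Relative to a set $V$, we say that:

- a site is *$E$-settled* if it is not in $V\setminus F_E$;
- a site $x\in E$ is *$E$-backed* if $V$ is stable at $x$ and every $x-\tau_je_j$, $j\notin I$, is $E$-settled.

Finally, $E$ is *$s$-good at $x\in E$* if $x$ is $E$-settled for every $V$ for which all sites of $E\cap B(x,s)$ are $E$-backed. This event depends only on the initial state and the sets $F_\sigma$ in $B(x,s+1)$. Given the closed sites, it is increasing in the set of seeds.

The following repair property prevents holes from accumulating as layers are added.

LEMMA 3.2. *A finite component $H$ of $V\cap E$ whose sites are all $E$-backed is contained in $F_E$.*

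PROOF. Fix a $\sigma$ that extends $\tau$. We show that $H\subset F_\sigma$ by induction on $\sigma\cdot x$. By stability, a site $x\in H$ that is not closed has two $\sigma$-predecessors in $V$. Those in $E$ belong to $H$, so they are in $F_\sigma$ by induction. Those outside $E$ are in $F_E$, since $x$ is backed. $\square$

Let $E$ have dimension $n\ge1$, let $z\in E$, and write $t=s^{1/(4d+6)}$. Define $Q(z,s)$ to be the event that every flat of dimension less than $n$ is $t$-good at each of its sites in $B(z,2s)$, and that every component of any $F_\sigma$ meeting $B(z,2s)$ has diameter at most $t$.

LEMMA 3.3. *Let $s$ be large and assume $Q(z,s)$. If all sites of $E\cap B(z,2s)$ are $E$-backed and all sites of $E\cap B(z,s)$ are $E$-settled, then all sites of $E\cap B(z,s+1)$ are $E$-settled.*

PROOF. Take $z=0$ and $x\in E$ with $s<|x|\le s+1$. By symmetry, assume $I=\{1,\dots,n\}$ and $x_1\ge\dots\ge x_n\ge0$. Let $k$ be the first index with $x_{k+1}<x_k/t^2$, or $k=n$ if there is none. Then $x_k\ge st^{-2d}$.

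Partition $E$ into flats $E'$ with free coordinates $k+1,\dots,n$, keeping the signs $\tau$ and giving the coordinates $1,\dots,k$ the sign $+$. These flats share one set $F'=F_{E'}\supset F_E$. We claim that $V\setminus F'$ does not meet $E\cap B(x,t+1)$.

Suppose it contains a site $y^0$ there. By $t$-goodness, the flat $E'$ through $y^0$ contains a site $y$ within distance $t$ of $y^0$ that is not $E'$-backed. Since $y$ is $E$-backed, we have $y^1=y-e_j\in V\setminus F'$ for some $j\le k$. Repeat this $N=\lceil t^{2d+2}\rceil$ times. All sites involved are within $O(Nt)=O(\sqrt s)$ of $x$, and

$$|y^N|^2\le s^2+O(st)-2Nx_k+O(Nx_k/t)<s^2,$$

because $Nx_k\ge st^2$. So $y^N$ is $E$-settled, a contradiction.

If $x\in V$, the claim and the bound on components of $F_\sigma$ confine the component of $x$ in $V\cap E$ to $B(x,t)$. Now Lemma 3.2 gives $x\in F_E$. $\square$

PROPOSITION 3.4. *Fix $p>0$. For every $m$, a flat $E$ fails to be $R$-good at a given site with probability $O(R^{-m})$.*

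PROOF. In dimension 0 this follows from Lemma 3.2. Let $E\ni0$ have dimension $n\ge1$. By induction and Lemma 3.1, $P(Q(z,s)^c)$ decays faster than any power of $s$. Choose a large integer $s_0$ such that $Q(z,s)$ holds for all integers $s\ge s_0$ with probability at least $1/2$.

Put $R_1=R^{1/4}$. Call $z\in E$ a *nucleus* if all sites of $E\cap B(z,s_0)$ are seeds or closed, and $Q(z,s)$ holds for $s_0\le s\le R_1$. By the Harris inequality, applied conditionally on the closed sites, this has probability at least some $b>0$ that does not depend on $R$.

In this definition, replace each $F_\sigma$ by the set generated by the closed sites in $B(z,5R_1)$. Every component of $F_\sigma$ is generated by the closed sites it contains. So by Lemma 3.1 the replacement matters with probability $O(R^{-m})$. The modified events are independent for sites more than $10R_1$ apart, and $E\cap B(0,R/4)$ contains at least $\sqrt R$ such sites.

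Therefore, with probability $1-O(R^{-m})$, there is a nucleus $z\in B(0,R/4)$ for which $Q(z,s)$ also holds for $R_1\le s\le R$. Suppose all sites of $E\cap B(0,R)$ are backed. Then those in $E\cap B(z,s_0)$ are settled, and repeated use of Lemma 3.3 shows that the origin is settled. $\square$

PROOF OF THEOREM 1. Let $E=\mathbf Z^d$, and let $V$ be the set of sites that are never occupied. Every site is backed. Letting $R\to\infty$ in Proposition 3.4 gives $V\subset F_{\mathbf 1}$ a.s. By Lemma 3.1, the components of $V$ are finite and $P(0\in V)\le Cq$.

Now restrict to a coordinate plane. If the origin is not in an infinite occupied component, then by planar duality some site $ke_1$, $k\ge0$, lies in a component of $F_{\mathbf 1}$ of diameter at least $k$, with diagonal adjacency allowed. This has probability at most $Cq$, which is less than 1 after decreasing $q_0$. Ergodicity completes the proof. $\square$

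**4. Walls in the scaling limit.** In the next three sections the rule is standard, $r=d$, and $q=1-\exp(-\lambda p^d)$ for a fixed $\lambda>0$.

A closed site $c$ can hold back several slightly different orthants. To get a sharp constant we must keep track of all of them. For nonempty $I\subset\{1,\dots,d\}$, let

$$O_I(c)=\bigcup_{j\in I}(c+e_j+\mathbf Z_+^d),\qquad \mathbf Z_+=\{0,1,\dots\}.$$

Its *edges in direction $i$* are the half-line $c+e_i+\mathbf Z_+e_i$ if $i\in I$, and the half-lines $c+e_j+\mathbf Z_+e_i$, $j\in I$, if $i\notin I$.

For $c+v\in O_I(c)$, the neighbor $c+v-e_k$ is outside $O_I(c)$ exactly when $v_k=0$, or when $v_k=1$ and $k$ is the only index in $I$ at which $v$ is positive. This gives two facts.

(E1) If $y$ is on an edge in direction $i$, then $y-e_k\notin O_I(c)$ for all $k\ne i$.

(E2) A site of $O_I(c)$ has at most $d-1$ neighbors outside $O_I(c)\cup\{c\}$, and at most $d-2$ if it is not on an edge.

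Let $T_i^I$ consist of the vectors $v$ and $v+e_k$, $k\ne i$, where $v=0$ if $i\in I$, and $v\in\{e_j:j\in I\}$ otherwise. Put

$$\tau_i^I(c)=\min\{t\ge3:\ c+v+te_i\text{ is a seed for some }v\in T_i^I\}.$$

This is the height at which a seed first breaks an edge in direction $i$.

In the limit, the closed sites become a Poisson process $\Pi$ of intensity $\lambda$ on $\mathbf R^d$. Give each point $x$ its own independent mean-one exponential variables $\mathcal E_{i,v}$, and define its *marks*

$$\xi_i^I(x)=\min_{v\in T_i^I}\mathcal E_{i,v},\qquad \bar\xi(x)=\max_{i,I}\xi_i^I(x).$$

LEMMA 4.1. *The initial state can be coupled with $\Pi$ so that, w.h.p. as $p\to0$, the following hold in the rescaled window $B(0,\log^3(1/p))$.*

(1) *The map $x\mapsto c=\lfloor x/p\rfloor$ matches points of $\Pi$ with closed sites, and $|p\tau_i^I(c)-\xi_i^I(x)|\le p^{3/4}$.*

(2) *For distinct points, each $|x_i-x_i'|$ differs by at least $p^{1/2}$ from 0 and from every mark. All points are at least $p^{1/2}$ away from any prescribed family of boundedly many hyperplanes $\{x_i=\mathrm{const}\}$.*

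(3) *No seed is within distance 10 of a closed site. No site on an edge of any $O_I(c)$ has two seeds within $\ell^1$-distance $2d$.*

PROOF. Declare $c$ closed when $pc+[0,p)^d$ contains a point of $\Pi$. Given the closed sites, the other sites are seeds independently with probability $p/(1-q)$. The position of the first seed on a half-line free of closed sites can thus be written as $3+\lfloor\mathcal E/p'\rfloor$, where $\mathcal E$ is exponential and $p'=p+O(p^2)$.

The half-lines $\{c+v+te_i:t\ge3\}$ of one closed site are disjoint. Those of two closed sites separated as in (2) share $O(1)$ sites. W.h.p. no shared site is a seed, so the exponentials can be taken independent. The number of points and all marks in the window are w.h.p. bounded by a power of $\log(1/p)$, and the assertions follow from union bounds. $\square$

For finite $X\subset\Pi$, let $O(X)=\bigcup_{x\in X}(x+[0,\infty)^d)$. A point $x\in X$ is *held* if, for some $I$,

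$$x+\xi_i^I(x)e_i\in\operatorname{int}O(X)\qquad\text{for all }i.$$

Let $\Omega\subset\mathbf R^d$ be a down-set, meaning that $w\le v\in\Omega$ implies $w\in\Omega$. We call $X$ a *wall in $\Omega$* if every $x\in X$ has an $I$ for which each $x+\xi_i^I(x)e_i$ lies in $\operatorname{int}O(X)$ or outside $\Omega$.

A *chain in direction $i$* is a finite sequence of points of $\Pi$ in which consecutive points $x,x'$ satisfy

$$0<x_i'-x_i\le\bar\xi(x),\qquad 0<x_j-x_j'\le\bar\xi(x')\quad(j\ne i).\tag{4.1}$$

Its *length* is the $\ell^1$-distance between its ends.

LEMMA 4.2. *Let $X$ be a wall in $\Omega$.*

(1) *If $w\in\Omega\cap\partial O(X)$, $x\in X$ and $x\le w$, then $\|w-x\|_\infty\le\bar\xi(x)$.*

(2) *If $x$ is minimal in $X$ and $x+\bar\xi(x)e_i\in\Omega$, then some minimal $x'\in X$ satisfies (4.1) and $x'<x+\xi_i^I(x)e_i$, with $I$ as in the definition of a wall.*

PROOF. If (1) fails, then $w\ge x+\xi_j^I(x)e_j$ for some $j$. The latter point is in $\Omega$, hence in $\operatorname{int}O(X)$, and then so is $w$.

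In (2), some $x'\in X$ satisfies $x'<x+\xi_i^I(x)e_i$. Choose the one with the least $x_i'$. It is minimal, and $x_i'>x_i$ since $x$ is minimal. The coordinatewise maximum of $x$ and $x'$ lies in $\Omega\cap\partial O(X)$, so (1) gives the rest of (4.1). $\square$

LEMMA 4.3. *There is a $c_0=c_0(d)>0$ with the following property. Put $\kappa=\min(1,c_0/\lambda)$. W.h.p. as $R\to\infty$, all marks in $B(0,R)$ are at most $\log^2R$, and along every chain in direction $i$ of length $S\ge R^{1/4}$ starting in $B(0,R)$, each coordinate $j\ne i$ decreases by more than $\kappa S$.*

PROOF. The first assertion follows from $P(\bar\xi>t)\le Ce^{-t}$. This bound also shows that $k+1$ given points, with increments $\Delta^1,\dots,\Delta^k$, form a chain with probability at most $C^{k+1}e^{-S/d}$. If $\sum_l|\Delta_j^l|\le\kappa S$, then

$$e^{-S/d}\le e^{-S/(3d)}\prod_l\exp\Big(-\frac{\|\Delta^l\|_1+|\Delta_j^l|/\kappa}{3d}\Big).$$

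In the expected number of such chains, each increment thus contributes a factor at most $C'\lambda\kappa$. This is at most $1/2$ for small $c_0$, so the expectation is $O(R^d\exp(-R^{1/4}/(3d)))$. $\square$

The critical ratio is defined by walls whose rim lies behind their center. Such pieces can be patched together, much like the local barriers in [6]. Let $a\in(0,1)$ and $s>0$, and let $u$ be a unit vector with all $u_i\ge a$. An *$(a,u,s)$-shield* is a set $X\subset\Pi\cap B(0,s)$ such that $0\in\operatorname{int}O(X)$ and every $x\in X$ with $u\cdot x\le as$ is held. Call $\lambda$ *shielding* if, for some $a$,

$$\sup_{u,s}P(\text{there is an }(a,u,s)\text{-shield})=1,$$

and put

$$\lambda_d=\inf\{\lambda:\lambda\text{ is shielding}\}.$$

The property is monotone in $\lambda$.

LEMMA 4.4. *For $0<\lambda<\lambda_d$ and $\alpha\in(0,1)$, there are $\epsilon\in(0,\alpha/1000)$ and $\eta>0$ such that, for every $\rho>0$ and every unit vector $u$ with all $u_i\ge\alpha$, the following event $G(u,\rho)$ has probability at most $1-\eta$: some $X\subset\Pi\cap B(0,\rho)$ lies in the slab $|u\cdot x|\le\epsilon\rho$, has $2\epsilon\rho u\in\operatorname{int}O(X)$, and has all its points in $B(0,\rho/2)$ held.*

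PROOF. We bend the flat wall into a shield, at the cost of a small increase in $\lambda$. Choose $\gamma\in(0,1/2)$ with $\lambda'=(1+2\gamma)^d\lambda<\lambda_d$. Put $\epsilon=\gamma\alpha/1000$ and $a=\gamma\alpha/200$. On $[-\rho,\rho]$, the function

$$g(t)=(1+\gamma)t-\gamma t^2/(2\rho)$$

has $1\le g'\le1+2\gamma$. Let $\Phi$ apply $g^{-1}$ to each coordinate, leaving the marks unchanged. The image of $\Pi\cap B(0,\rho)$ is Poisson with intensity at most $\lambda'$. Since $g^{-1}$ is an increasing contraction, held points remain held.

If $x\in X$ is not held, then $y=\Phi(x)$ has $|y|\ge\rho/4$, and

$$(1+\gamma)\,u\cdot y=u\cdot x+\frac{\gamma}{2\rho}\sum_iu_iy_i^2\ge\Big(\frac{\gamma\alpha}{32}-\epsilon\Big)\rho.$$

As $|\Phi(2\epsilon\rho u)|\le2\epsilon\rho$, the set $\Phi(X)-\Phi(2\epsilon\rho u)$ is an $(a,u,2\rho)$-shield. The lemma follows because $\lambda'$ is not shielding. $\square$

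To pass from flat walls to arbitrary ones, we use *quantitative differentiation* ([7]; see also [5]). For every $n$ and $\delta>0$ there is an $N$ with the following property. If $f$ is 1-Lipschitz on a cube $Q_0\subset\mathbf R^n$, then the dyadic subcubes $Q$ on which $f$ is not uniformly within $\delta\operatorname{side}(Q)$ of an affine function have total volume at most $N|Q_0|$. The idea that random obstacles force roughness at many scales goes back at least to [1].

PROPOSITION 4.5. *Assume that $\lambda<\lambda_d$ or $\lambda\le c_0$, and fix $\beta\in(0,1)$. W.h.p. as $R\to\infty$, there are no $X\subset\Pi\cap B(0,R)$ and $y\in\partial O(X)\cap B(0,R)$ such that $X$ is a wall in $\{v:v<y+\beta R\mathbf 1\}$.*

PROOF. Suppose that $X$ and $y$ exist and that the event of Lemma 4.3 holds. Lemma 4.2 produces a chain of length at least $R^{1/4}$. This is impossible when $\kappa=1$, which settles the case $\lambda\le c_0$.

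Now let $\lambda<\lambda_d$. Put $\alpha=\kappa/(4\sqrt d)$, take $\epsilon$ and $\eta$ from Lemma 4.4, and let $\delta$ be small. In this proof $c$ and $C$ depend only on $d$.

We have $\partial O(X)=\{h+f(h)\mathbf 1:h\perp\mathbf 1\}$, where $f(h)=\min_{x\in X}\max_i(x_i-h_i)$ is 1-Lipschitz. Identify $\mathbf 1^\perp$ with $\mathbf R^{d-1}$. Choose a cube $Q_0$ with integer center and side $c\beta R$, over which the surface lies in $B(y,\beta R/2)$. By quantitative differentiation, there is a dyadic generation, of side $s\in[2^{-2N-2}\sqrt R,\sqrt R]$, in which at least half of the cubes admit an affine approximation within $\delta s$. Call these cubes *flat*, and let $M\ge c\beta\sqrt R$ be the number of cubes in the generation. Round the slopes of each approximation to multiples of $\delta$, and its central value to a multiple of $\delta s$.

Over a flat cube $Q$, the surface is within $C\delta s$ of the resulting plane. Let $u$ be the unit normal of that plane with $u\cdot\mathbf 1>0$. We claim that all $u_i\ge\alpha$. Since $O(X)$ is invariant under adding nonnegative vectors, all $u_i\ge-C\delta$, and so $\max_ju_j\ge1/\sqrt d$. Let $u_i$ be the smallest coordinate. By Lemma 4.2, we can follow a chain in direction $i$ on the surface, starting near the center of $Q$, until its length first exceeds $s/8$. Its displacement $\Delta$ satisfies $|u\cdot\Delta|\le C\delta s$, $\|\Delta\|_1\le s/4$, and $\Delta_j\le-\kappa s/8$ for $j\ne i$. Hence $u_i\ge\kappa/(2\sqrt d)-C\delta\ge\alpha$.

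Put $\rho=C\delta s/\epsilon$, with $C$ large enough that the surface over $Q$ is within $\epsilon\rho$ of the plane. Let $w$ be a point of the plane over the middle half of $Q$. By Lemma 4.2, and since $\rho\gg\log^2R$, the minimal points of $X$ in $B(w,\rho)$ realize the translate of $G(u,\rho)$ to $w$. Each flat cube therefore supplies at least $c\epsilon/\delta$ such events, in disjoint balls determined by its plane.

It remains to count the families of planes. There are polynomially many choices, in $R$, for $Q_0$, for $s$, and for the rounded value of $f$ at the center of one cube. By the Lipschitz property, there are then at most $(C/\delta)^{CM}$ choices for the other rounded central values, the set of flat cubes, and their planes. By independence, each choice is realized with probability at most $(1-\eta)^{c\epsilon M/\delta}$. For small $\delta$, the product of the last two bounds is at most $e^{-M}$. $\square$

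**5. Growth below the critical ratio.** In this section $\lambda$ is as in Proposition 4.5. Let $L$ be a multiple of 10 with $R=pL\sim\log^2(1/p)$.

A box $\Lambda=\prod_i[1,L_i]$ is *supported* on the faces $y_j=0$, $j<d$, if the sites adjacent to it on these faces are occupied. Its other faces are *far*. Its two *far corners* are the vertices with $y_j=L_j$ for all $j<d$. We use the same terms for symmetric images of this arrangement.

LEMMA 5.1. *Let all $L_i\in[L/5,L]$. Run the dynamics inside a supported box $\Lambda$, keeping all other outside sites unoccupied. W.h.p., every site of $\Lambda$ that is not closed becomes occupied, except within the cubes of side $L/10$ at the two far corners.*

PROOF. Call the level $y_d=h=\lceil L_d/2\rceil$ the *middle plane*. Assume the event of Lemma 4.1, with this plane and the faces of $\Lambda$ as the prescribed hyperplanes. Assume the event of Lemma 4.3 with radius $dR$. Assume also that every segment of $t_0=\lceil2dp^{-1}\log(1/p)\rceil$ sites of $\Lambda$ in direction $e_d$ contains a seed.

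Let $W$ be the set of sites of $\Lambda$ that are neither closed nor ever occupied, and suppose $W\ne\varnothing$. Each site of $W$ has at least $d+1$ unoccupied neighbors. Put

$$\Sigma(y)=y_1+\dots+y_{d-1},\qquad\psi(y)=\Sigma(y)+\tfrac\kappa2|y_d-h|,$$

and let $y^0$ minimize $\psi$ on $W$, with value $\psi_0$. By symmetry, assume $y^0_d\ge h$. If $y^0_d=h$, we may also assume that no closed site lies on or next to the half-line $y^0+\mathbf Z_+e_d$, because at most one lies on or next to the whole line.

Let $W^+=W\cap\{y_d\ge h\}$. Then $y^0$ is minimal in $W^+$, and every site of $W$ on the middle plane has $\Sigma\ge\psi_0$.

*Step 1: $W^+$ gives a wall.* A minimal site of $W^+$ above the middle plane must have a closed lower neighbor $c$, and it has only one. All its $d$ upper neighbors are therefore unoccupied. Let $I(c)$ be the set of $j$ for which $c+e_j$ is such a minimal site. Let $X\subset\Pi$ correspond to the closed sites with $I(c)\ne\varnothing$. All points of $X$ are minimal in $X$.

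Follow an edge of $O_{I(c)}(c)$ in direction $i$. Say that it is *cut* at a site $y$ if $y\notin\Lambda$, or if $y-e_k\in W^+$ for some $k\ne i$. Past the initial site, there are no closed sites on or next to the edge. So if $y\in W$ and the edge is not cut at $y$, then $y$ has $d-1$ occupied neighbors, and all its upper neighbors are unoccupied. By induction, and by the definition of $\tau_i^{I(c)}(c)$, some edge in direction $i$ is cut at height at most $\tau_i^{I(c)}(c)$.

If the cut is inside $\Lambda$, there is a minimal site $z\le y-e_k$ of $W^+$. By (E1), $z$ either lies on the middle plane or belongs to a different closed site. In the second case, Lemma 4.1 shows that the corresponding points of $X$ satisfy $x'<x+\xi_i^{I(c)}(x)e_i$.

From now on, rescale all lengths, including $\Sigma$ and $\psi$, by $p$. We have shown that $X$ is a wall in

$$\Omega=\{v:\ v_i+p^{2/3}<pL_i\text{ for all }i,\quad\Sigma(v)+p^{2/3}<\psi_0\}.$$

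Put $\beta=\kappa/(40d)$.

*Step 2: $y^0$ is within $\beta R$ of the top face.* Suppose not. If $y^0$ is above the middle plane, let $c$ be its closed lower neighbor. Otherwise, follow the half-line above $y^0$. As in Step 1, it stays in $W$ until it acquires a neighbor $y-e_j\in W^+$ with $j<d$, and this happens within $t_0$ sites. A minimal site below that neighbor has $\Sigma<\psi_0$, so it is above the middle plane. Let $c$ be its closed lower neighbor.

An edge of $c$ in direction $d$ is cut before it reaches the top. The resulting site $z$ is not on the middle plane, since it would then lie below the initial site of the edge, which is minimal. We thus obtain $x\in X$ with

$$\Sigma(x)\le\Sigma(y^0)-p^{1/2}/2,\qquad x_d\le y^0_d+o(R).$$

By Lemma 4.2, a chain in $X$ in direction $d$ can be followed from $x$ for length $S\sim\beta R/2$. By Lemma 4.3, it lowers $\psi$ by at least $\kappa S/2$. Its last point is next to a site of $W$, which contradicts the choice of $y^0$.

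*Step 3: $y^0$ is within $\beta R$ of each far face with $i<d$.* By Step 2, $y^0$ is above the middle plane and $\psi_0-\Sigma(y^0)\ge2\beta R$. Suppose that $y^0$ is farther than $\beta R$ from far face $i$. From the point of $X$ next to $y^0$, follow a chain in direction $i$ for length $S\sim\beta R/2$. All other coordinates decrease by at least $\kappa S$. Its last point $y\in\partial O(X)$ therefore satisfies

$$\{v:v<y+\tfrac{\kappa\beta}{4d}R\mathbf 1\}\subset\Omega.$$

By Proposition 4.5, w.h.p. this does not happen.

Hence $\psi\ge\max_\Lambda\psi-d\beta R-o(R)$ on all of $W$. It follows that $W$ lies within $\ell^\infty$-distance $R/20+o(R)$ of the two far corners. $\square$

Next we reduce threshold $d$ to threshold $d-1$ on blocks, as was done for $d=3$ in [13]. The new difficulty is that the corners of a block need not fill.

PROPOSITION 5.2. *If $\lambda<\lambda_d$ or $\lambda\le c_0$, then w.h.p. the origin is eventually occupied.*

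PROOF. Tile $\mathbf Z^d$ by blocks of side $L$, with the origin at the center of one of them, and put $b=L/10$. In coordinates $[1,L]^d$ on a block, let $S_i$ be the slab $2b<y_i\le L-2b$.

Call the block *permeable* if it has no closed site with a coordinate in $\{1,2b+1,L-2b,L\}$, and if the conclusion of Lemma 5.1 holds for the boxes listed below and all their symmetric images. This depends only on the initial state in the block, and it holds w.h.p. A permeable block is *full* if, outside its $2^d$ corner cubes of side $b$, all sites that are not closed are eventually occupied.

We claim that a permeable block with full neighbors in $d-1$ different directions is full. Say these neighbors lie across the faces $y_j=0$, $j<d$.

(1) The box $\{b<y_d\le L-b\}$ is supported by the neighbors. Hence $S_d$ fills, apart from its closed sites.

(2) For $i<d$, the box $\{b<y_i\le L-b,\ y_d>L-2b\}$ is supported by $S_d$ and by the neighbors in directions other than $i$. The same is true of its mirror image in $\{y_d\le2b\}$. Hence $S_i$ fills.

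(3) The complement of $S_1\cup\dots\cup S_{d-1}$ consists of $2^{d-1}$ boxes. Each is supported by these slabs, and its far corners are vertices of the block.

This proves the claim. Now regard blocks consisting entirely of seeds as seeds, and blocks that are not permeable as closed. The full blocks include all those occupied by the modified rule with threshold $d-1$. By Theorem 1, whose bound is uniform in the density of seeds, the block of the origin is full w.h.p. $\square$

**6. Lack of growth above the critical ratio.** We use shields to enclose every place where large-scale growth could begin. Barriers made of orthants with closed corners appear in [13, 14]. The scattered seeds outside the enclosures are handled by the rectangles process of [2].

LEMMA 6.1. *Suppose that no site of $S\subset\mathbf Z^d$ has more than $m$ sites of $S$ within $\ell^1$-distance $4m$. Then $S$ lies in a union $A$ of boxes at mutual $\ell^1$-distance more than 2. Each box has $\ell^1$-diameter at most $2m-2$ and is the bounding box of a subset of $S$. No site outside $A$ has two neighbors in $A$.*

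PROOF. Start with singletons. Repeatedly replace two boxes at distance at most 2 by their bounding box. A box built from $k$ sites has diameter at most $2k-2$. The first box with $k>m$ would have $k\le2m$, contrary to the assumption. So the process stabilizes locally, and its limit has the stated properties. $\square$

PROPOSITION 6.2. *For each $a\in(0,1)$ there is an $\eta(a)>0$ such that, if for some $u$ and $s$ an $(a,u,s)$-shield exists with probability at least $1-\eta(a)$, then w.h.p. the origin is never occupied. In particular, this conclusion holds for every shielding $\lambda$.*

PROOF. Put $N=\lceil100d/a\rceil$, $\varepsilon=a/6$ and $K=10dN$. Let $\eta(a)=2^{-d-1}\eta_0$, with $\eta_0$ from Lemma 2.1. The reflected vectors $u_\sigma=(\sigma_iu_i)_i$ satisfy (2.1). Tile $\mathbf Z^d$ by the blocks $Lz+[0,L)^d$, $z\in\mathbf Z^d$, where now $L=\lceil s/(Np)\rceil$.

Say that block $z$ is *$\sigma$-protected* if there is a family of closed sites $c\in B(Lz,2NL)$, each with an orthant $O_{I(c)}(c)$ reflected about $c$ to point in direction $\sigma$, whose union $U$ has the following properties.

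(P1) $U$ contains the sites of the block and all their neighbors.

(P2) Each $c$ is remote or secure. It is *remote* if its block $z'$ has $u_\sigma\cdot(z'-z)\ge aN/2$. It is *secure* if every site $y$ on its edges that has a neighbor outside $U$ satisfies three conditions: $\|y-Lz\|_\infty\le3NL$; no neighbor of $y$ in the orthant of $c$ is a seed; and at most one seed is within $\ell^1$-distance $2d$ of $y$.

On the event of Lemma 4.1, a reflected shield centered at $L(z-2\sigma)$ makes $z$ $\sigma$-protected. Indeed, points that are not held are remote, by the choice of $N$. Held points are secure, because their edges enter the interior of another orthant well before the heights $\tau_i^I$.

Call $z$ a *defect* if it is not $\sigma$-protected for some $\sigma$, or if a site of its block has more than $d$ seeds within $\ell^1$-distance $4d$. The second possibility has probability $O(L^dp^{d+1})=O(p)$. So for small $p$, Lemma 2.1 applies to the defects.

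For a cell $Z=\bigcap_\sigma P_\sigma$, consider all pairs $(z,\sigma)$ with $z\notin P_\sigma$ and $\operatorname{dist}(z,Z)\le1$. Such a $z$ lies in no cell, so it is not a defect. Let $U_Z$ be the union of the corresponding sets $U$. Let $C_Z$ consist of the sites that lie in blocks $z\in Z$ but not in $U_Z$. We need three observations.

(1) *Every defect block in $Z$ lies in $C_Z$.* If block $z'$ meets the set $U$ of a pair $(z,\sigma)$, then $z'+3N\sigma\notin P_\sigma$ by (2.2). Thus $B(z',K)\not\subset Z$.

(2) *A site outside $C_Z$ and adjacent to it lies in a block of $Z$, hence in $U_Z$.* Otherwise its block belongs to one of the pairs, and (P1) puts all its neighbors in $U_Z$.

(3) *The orthant of a remote site meets no block of $Z$.* Its block $z'$ has $|z'-z|\le3N$. By (2.2), this block and all others meeting the orthant are outside $P_\sigma$.

Let $\mathcal C=\bigcup_ZC_Z$. By (1), Lemma 6.1 applies with $m=d$ to the seeds outside $\mathcal C$, and gives a set $A$. Then $\mathcal C\cup A$ contains all seeds. We claim that growth cannot leave it.

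Let $y\notin\mathcal C\cup A$. It has at most one neighbor in $A$, so we may assume that it is adjacent to some $C_Z$. By (2), this $Z$ is unique. By (2) and (3), $y$ lies in the orthant $O\subset U_Z$ of a secure site. If $y$ is not on an edge of $O$, then by (E2) it has at most $(d-2)+1$ neighbors in $\mathcal C\cup A$ that are not closed. If $y$ is on an edge, then any box of $A$ next to $y$ is a single seed, which by (P2) lies outside $O$. So (E2) again gives at most $d-1$ such neighbors. This proves the claim.

Each component of $\mathcal C\cup A$ is a box of $A$ or lies within distance $2d$ of a single $C_Z$. By Lemma 2.1(3), the occupied component of the origin, if there is one, lies w.h.p. in $B(0,p^{-2})$. It is then generated by the seeds in that ball. W.h.p. these seeds satisfy the assumption of Lemma 6.1 with $m=2d$, since $p^{-2d}p^{2d+1}\to0$. The origin can then be occupied only if it is within distance $4d$ of a seed, which has probability $O(p)$. $\square$

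PROOF OF THEOREM 2. Propositions 5.2 and 6.2 show that no $\lambda\le c_0$ is shielding. Hence $\lambda_d>0$.

To see that $\lambda_d<\infty$, take $u=\mathbf 1/\sqrt d$, $s=1$ and $a=1/(5\sqrt d)$. A point near $-\mathbf 1/(8d)$ with all marks larger than 1, together with one point near each $e_i/2-\mathbf 1/(4d)$, forms a shield. Such points exist with probability tending to 1 as $\lambda\to\infty$. So Proposition 6.2 applies for large $\lambda$, and by Proposition 5.2 such a $\lambda$ is at least $\lambda_d$.

Finally, replacing empty sites by closed ones can only shrink the occupied set. If $\limsup q/p^d<\lambda<\lambda_d$, compare with Proposition 5.2 at $\lambda$. If $\liminf q/p^d>\lambda>\lambda_d$, then $\lambda$ is shielding, and we compare with Proposition 6.2. $\square$

**7. Final remarks.**

REMARK 1 (The modified rule with $r=d$). The exponent is again $d$. Since the modified rule occupies fewer sites, the final density tends to 0 if $\liminf q/p^d>\lambda_d$.

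Conversely, suppose that $q=o(p^d/\log^d(1/p))$, and use blocks of side $\lceil dp^{-1}\log(1/p)\rceil$. W.h.p. a block has no closed site and has a seed on every axis-parallel line. Such a block fills, line by line, once it has completely occupied neighbors in $d-1$ directions. By Theorem 1, the final density tends to 1.

Theorem 2 itself cannot hold for this rule in general, as there is a logarithmic correction when $d=2$ [12].

REMARK 2 (The critical ratio). Our proof does not compute $\lambda_d$, and it gives no information when $q/p^d\to\lambda_d$. It also concerns only the limit $p\to0$. For fixed $p$, the walls of Section 4 need support from their rims, and in three or more dimensions it seems hard for them to close up around a large unoccupied region. This suggests the following.

CONJECTURE 7.1. *For the standard rule with $r=d\ge3$ and every sufficiently small $p>0$, the final density is a discontinuous function of $q$.*
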